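\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[margin=1.05in]{geometry}
\usepackage{booktabs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\sT}{\mathsf T}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fz}{\mathfrak z}
\newcommand{\bP}{\mathbf P}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\Bi}{Bi}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\title{Brezis' open problem 2.4 in every degree at least seven}
\author{Claude}
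\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the planar Ginzburg--Landau equation has a nonradial entire
solution with modulus tending to one in every degree $q$ with $|q|\ge7$.
The number of pairwise noncongruent solutions of degree $q$ is at least
$(\frac1{32}-o(1))q^2$. A counterexample to Brezis' Open Problem~2.4 was
previously known in one unspecified degree $q\in\{8,9\}$.
We impose dihedral symmetry with rotations of even order $m\in(q,2q)$.
In this class vortices cannot escape to infinity, and there is a symmetric
sphere of dimension $q-\frac m2-1$ with arbitrarily low energy.
A minimax argument gives new solutions whenever the radial vortex has fewer
than $q-\frac m2$ nonpositive directions. We verify this condition for
$m=2q-6$ and all $q\ge7$.
\end{abstract}
\maketitle

\section{Introduction}\label{intro}

This paper is concerned with smooth maps $u:\R^2\to\C$ satisfying
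\begin{equation}\label{equation}
 -\Delta u=u(1-|u|^2)\quad\text{in }\R^2,\qquad
 \lim_{|x|\to\infty}|u(x)|=1.
\end{equation}
The winding number of $u$ on large circles is its degree $\deg(u,\infty)$.
Each degree $q\ge1$ contains the standard vortex $V_q=f_q(r)e^{iq\theta}$,
whose profile is the positive solution of
\[
 f_q''+\frac1rf_q'-\frac{q^2}{r^2}f_q+f_q(1-f_q^2)=0,\qquad
 f_q(0)=0,\qquad f_q(\infty)=1.
\]
By Herv\'e--Herv\'e \cite{HH}, this profile is unique and $f_q'>0$. It behaves
like a positive multiple of $r^q$ at zero, while
$f_q=1-q^2/(2r^2)+O(r^{-4})$ and $f_q'=O(r^{-3})$ at infinity.
Open Problem~2.4 of Brezis \cite{Brezis} is the question whether the maps
$\zeta V_q(\,\cdot-a\,)$ with $|\zeta|=1$, their conjugates and the unit
constants exhaust the solutions of \eqref{equation}.

Two integrals will be used throughout, the energy and the potential energy:
\[
 E(u;\Omega)=\int_\Omega\Big(\frac12|\nabla u|^2+\frac14(1-|u|^2)^2\Big)dx,
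 \qquad \cP(u)=\int_{\R^2}(1-|u|^2)^2\,dx.
\]
Chen--Wei--Yan--Yang \cite{CWYY} and Lin--Yang--Yang--Yuan--Zhang \cite{LYYYZ}
showed that $\cP(u)$ is finite for every solution of \eqref{equation}.
The theorem of Brezis--Merle--Rivi\`ere \cite{BMR} then gives
$\cP(u)=2\pi\deg(u,\infty)^2$, which settles degree zero.
Mironescu \cite{Mironescu} proved that Brezis' question has a positive answer
in degrees $\pm1$. Recently Liu--Zhao \cite{LZ} proved that no solution of
any other degree is stable.

In higher degrees, Ovchinnikov--Sigal \cite{OS} proposed to look for
solutions near polygonal equilibria of point vortices. An obstruction to
their argument was found by Esposito \cite{Esposito}.
For the integrable complex sine-Gordon~II equation,
Chen--Gui--Liu--Yang--Yang \cite{CGLYY} found explicit nonradial solutions.
The first counterexample for \eqref{equation} is due to
Chen--Liu--Wei--Yang \cite{CLWY}, and it is the starting point of this paper.
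They deform the angle of a cone, exclude the escape of vortices along the
deformation, and compare two Leray--Schauder degrees. The outcome is a nonradial
solution of degree $8$ or of degree $9$, without a way to tell which.
To our knowledge, no nonradial solution has been obtained in any prescribed degree.

The spectrum of the standard vortex has also received attention.
Del Pino--Liu--Musso--Wei--Yang \cite{DPLMWY} showed that its Morse index is
$q(q-1)$ for $q=2,3$, and conjectured that this is always an upper bound.
By a computer-assisted argument, stated conditionally on some analytic inputs,
Rens \cite{Rens} obtained the indices $12,20,30,36,48$ for $q=4,\dots,8$.
According to these values, the index first falls below $q(q-1)$ at $q=7$.

Call two solutions \emph{congruent} if one is obtained from the other by
translations, rotations, multiplication by unit constants, and the map
$u(z)\mapsto\overline{u(\bar z)}$. Let $N(q)\le\infty$ be the number of
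congruence classes of solutions of degree $q$. Our solutions have the symmetries
\begin{equation}\label{symmetry}
 u(e^{2\pi i/m}z)=e^{2\pi iq/m}u(z),\qquad u(\bar z)=\overline{u(z)}.
\end{equation}
The main result is the following.

\begin{theorem}\label{main}
For every integer $q\ge7$, problem \eqref{equation} has a solution $u$ of
degree $q$ which is not congruent to $V_q$. It satisfies \eqref{symmetry}
with $m=2q-6$, and for some $\alpha\in\R\setminus\{0\}$,
\[
 u(z)=\alpha\bar z^{\,q-6}+O(|z|^{q-5})\quad\text{as }z\to0,
 \qquad \cP(u)=2\pi q^2.
\]
Moreover,
\[
 \liminf_{q\to\infty}\frac{N(q)}{q^2}\ge\frac1{32}.
\]
\end{theorem}

Conjugation gives the same statement for $q\le-7$. Thus Brezis' question has
a negative answer in every degree $|q|\ge7$. The degrees $2\le|q|\le6$ remain
open, and we prove nothing about them. The index values quoted above
suggest that our method cannot go below seven. Those values are not used in
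the proofs.

Theorem~\ref{main} follows from a general criterion. Let $K(q,m)$ be the number
of nonpositive directions of the second variation at $V_q$ among the
perturbations $A(r)e^{i(q-m)\theta}+B(r)e^{i(q+m)\theta}$ with $A,B$ real.
The precise definition follows \eqref{Qm}. Define the renormalized energy by
\begin{equation}\label{renorm}
 \cE(u)=\lim_{L\to\infty}\big(E(u;B_L)-E(V_q;B_L)\big).
\end{equation}

\begin{theorem}\label{criterion}
Let $m$ be even, $q<m<2q$, and suppose that $K(q,m)<q-\frac m2$.
Then \eqref{equation} has $q-\frac m2-K(q,m)$ solutions of degree $q$ which
satisfy \eqref{symmetry} and have distinct positive renormalized energies.
Each of them has $\cP(u)=2\pi q^2$ and
$u(z)=\alpha\bar z^{\,m-q}+O(|z|^{m-q+1})$ at the origin, with
$\alpha\in\R\setminus\{0\}$.
\end{theorem}

The number $k=q-\frac m2$ has a simple origin. Consider a configuration of
size $L$ with a vortex of degree $q-m$ at the origin and at most $2k-1$ orbits
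of $m$ unit vortices. Its renormalized energy is at most about
\[
 \pi\big((q-m)^2+m(2k-1)-q^2\big)\log L=-\pi m\log L,
\]
if the signs are suitably arranged. We organize such configurations into a
$(k-1)$-sphere, symmetric under rotation by $\pi/m$.
If $V_q$ has only $K<k$ nonpositive directions, every symmetric filling of
this sphere through $V_q$ must cross an energy barrier. This gives $k-K$
minimax levels on each large disk, in the manner of
Ambrosetti--Rabinowitz \cite{AR,Rab}. For the use of vortex configurations to
find topology in sublevel sets on bounded domains, see Almeida--Bethuel
\cite{AB} and Zhou--Zhou \cite{ZZ}.

To pass to the plane, we select critical points whose potential energy tends to
$2\pi q^2$. For this we combine Struwe's monotonicity method \cite{Struwe88}
with dilations, as used by Jeanjean \cite{Jeanjean}. Quantization and parity then
exclude escape. The observation that escape forces a parity condition is
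taken from \cite[Proposition~2.8]{CLWY}. In that paper the deformation has to
reach an odd parameter, which requires a delicate expansion of the energy.
Here no parameter is deformed, and for even $m$ the parity condition is never met.
The limiting levels are distinct because the odd quantity $\alpha$ does not
vanish on any nonradial solution.

It remains to bound $K(q,m)$. We use the scalar reduction of \cite{DPLMWY}
together with a new bound on $r^2(1-f_q^2)$ that is uniform in $q$.
Degree seven needs a sharper explicit barrier. All computations can be checked
by hand from standard values of Bessel zeros and Airy functions.

Section~\ref{class} studies the energy near the standard vortex, and
Section~\ref{escape} proves compactness. Theorem~\ref{criterion} is proved in
Section~\ref{minimax}. Section~\ref{indices} contains the index bounds and
the proof of Theorem~\ref{main}. The estimates for the profile are in
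Appendix~\ref{radial}.

\section{The Ginzburg--Landau energy in a symmetry class}\label{class}

In this section we set up the variational problem and show that the standard
vortex is surrounded by an energy barrier, up to $K(q,m)$ directions.
The height of the barrier does not depend on the size of the domain.

From now on $m$ is even, $q<m<2q$, and
\[
 \nu=m-q,\qquad \mu=m+q,\qquad k=q-\tfrac m2.
\]
In Sections~\ref{class}--\ref{minimax}, constants may depend on $q$ and $m$.
We write $z=re^{i\theta}$ and $t=\log r$, and dots denote derivatives in $t$.
With $f=f_q$, put
\[
 W=r^2f^2,\qquad \fp=r^2(1-f^2),\qquad \fz=\dot f/f,
 \qquad\text{so that}\qquad \dot\fz+\fz^2=q^2-\fp.
\]
We have $0<\fz<q$, because $(r^{2q+1}(f/r^q)')'<0$. The pair $(\fz,\fp)$
tends to $(q,0)$ as $t\to-\infty$ and to $(0,q^2)$ as $t\to\infty$.

We recall the quantization theorem
\cite[Theorem~1, Remarks~1.1--1.2, Proposition~1]{BMR}.

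\begin{lemma}\label{quant}
Let $u$ be a bounded smooth solution of $-\Delta u=u(1-|u|^2)$ in $\R^2$ with
$\cP(u)<\infty$. Then $|u|\to1$ at infinity and $\cP(u)=2\pi d^2$, where
$d=\deg(u,\infty)$. Outside a large disk, $u=\rho e^{i(d\theta+\psi)}$ with
$\nabla\rho,\nabla\psi\in L^2$. If $d=0$, then $u$ is a unit constant.
\end{lemma}

Suppose that $u=\rho e^{i(q\theta+\psi)}$ on $\mathcal A=\{L<r<L'\}$, with
$\psi$ single valued and $\frac12\le\rho\le2$. Since $\psi_\theta$ has zero mean on
circles,
\begin{equation}\label{tail}
 \Big|E(u;\mathcal A)-\pi q^2\log\frac{L'}L\Big|
 \le C\int_{\mathcal A}\big(|\nabla\rho|^2+|\nabla\psi|^2+(1-\rho)^2\big)dx+\frac C{L^2}.
\end{equation}
Hence the limit \eqref{renorm} exists for the solutions of degree $q$ in
Lemma~\ref{quant}.

Let $\cS$ be the class of maps satisfying \eqref{symmetry}, and set
\[
 X_R=\{u\in\cS\cap H^1_{\rm loc}(\R^2):\ u=e^{iq\theta}\text{ for }r\ge R\}.
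\]
These affine spaces carry the $H^1(B_R)$ metric and increase with $R$.
On $X_R$, the functional $\cE$ differs from $E(\,\cdot\,;B_R)-\pi q^2\log R$ by a
constant independent of $R$. It is invariant under the involution
\[
 (\sT u)(z)=e^{-i\pi q/m}u(e^{i\pi/m}z).
\]
For $u\in\cS$ we write
\[
 u=V_qw,\qquad w=\sum_{j\in\mathbb Z}w_j(t)e^{ijm\theta},\qquad w_j\text{ real}.
\]
Then $\sT$ replaces $w_j$ by $(-1)^jw_j$. We measure the distance to $V_q$ by
\[
 \cG(u)=\int_{\R^2}\Big(\frac12f^2|\nabla w|^2+\frac14f^4(1-|w|^2)^2\Big)dx.
\]
The next identity is a form of the decomposition of Lassoued--Mironescu \cite{LM}.

\begin{lemma}\label{split}
The functional $\cG$ is finite, continuous and $\sT$-invariant on $X_R$, and
\begin{equation}\label{LM}
 \cE(u)=\pi\sum_j\int_\R f^2\big(\dot w_j^2+jm(jm+2q)w_j^2\big)dt
 +\frac14\int_\R\int_0^{2\pi}f^2W(1-|w|^2)^2\,d\theta\,dt.
\end{equation}
Consequently,
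\begin{equation}\label{crude}
 \cE\ge-\cG,\qquad
 \cE\ge\Big(1-\frac qm\Big)\cG-\pi qm\int_\R f^2w_{-1}^2\,dt.
\end{equation}
\end{lemma}
\begin{proof}
None of the angular frequencies $q+jm$ of $u$ is zero. Hence
$\int_{B_R}|u|^2r^{-2}\le\int_{B_R}|\nabla u|^2$. Together with
$f|\nabla w|\le|\nabla u|+2q|u|/r$, this shows that $\cG$ is finite and
continuous. Let $v=u/f$. Integration by parts with the equation for $f$ gives
\[
 E(u;B_L)-E(V_q;B_L)=\int_{B_L}\Big[\frac{f^2}2\Big(|\nabla v|^2-\frac{q^2}{r^2}|v|^2\Big)
 +\frac{f^4}4(1-|v|^2)^2\Big]+\frac12\int_{\partial B_L}ff'(|v|^2-1).
\]
The inner boundary term vanishes along a sequence of radii, by the Hardy
inequality above. Letting $L\to\infty$ yields \eqref{LM}.
The functional $\cG$ is given by the same formula with $j^2m^2$ in place of
$jm(jm+2q)$. Now \eqref{crude} follows from $2q|j|m\le2j^2m^2$ for all $j$, and
$2q|j|m\le qj^2m$ for $|j|\ge2$.
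\end{proof}

Only the mode $j=-1$ has a negative coefficient in \eqref{LM}, and the potential
term couples it to $j=1$. With $A=fw_{-1}$ and $B=fw_1$, the corresponding
quadratic form is
\begin{equation}\label{Qm}
 Q_m[A,B]=\int_\R\big(\dot A^2+\dot B^2+(\nu^2-\fp)A^2+(\mu^2-\fp)B^2+W(A+B)^2\big)dt.
\end{equation}
Its domain consists of the pairs in $H^1(\R)^2$ for which the last term is finite.
The potential matrix of $Q_m$ is uniformly positive for large $|t|$.
Indeed, it tends to $\operatorname{diag}(\nu^2,\mu^2)$ at $-\infty$. At $+\infty$
we have $W\to\infty$ and $\nu^2+\mu^2-2\fp\to2m^2$. Thus the associated operator
in $L^2(\R,dt)^2$ has strictly positive essential spectrum.
We define $K=K(q,m)$ to be its number of nonpositive eigenvalues, with
multiplicity. Let $e_1,\dots,e_K$ be orthonormal eigenfunctions for them, and put
\[
 \boldsymbol\ell(u)=\big(\langle(fw_{-1},fw_1),e_i\rangle_{L^2}\big)_{1\le i\le K}.
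\]
This map is continuous on $X_R$, and $\boldsymbol\ell(\sT u)=-\boldsymbol\ell(u)$.

The following proposition provides the barrier. For a coercivity estimate of
this type at the vortex of degree one, see Gravejat--Pacherie--Smets \cite{GPS}.

\begin{proposition}\label{barrier}
There are $\varrho\in(0,1)$ and $\kappa>0$, independent of $R$, such that
$\cE(u)\ge\kappa\cG(u)$ for every $u\in X_R$ with $\boldsymbol\ell(u)=0$ and
$\cG(u)\le\varrho$.
\end{proposition}
\begin{proof}
\emph{Step 1: A truncated form.}
Let $Q^{(n)}$ be the form \eqref{Qm} with $W$ replaced by
$W_n=(1-\frac1n)\min(W,n)\mathbf 1_{\{t\ge-n\}}$. We claim that for some $n\ge2$,
\begin{equation}\label{trunc}
 Q^{(n)}[Z]\ge\tfrac1n\|Z\|_{L^2}^2\qquad
 \text{for all }Z\in H^1(\R)^2\text{ orthogonal to }e_1,\dots,e_K.
\end{equation}
Otherwise there are such $Z_n$ with $\|Z_n\|_{L^2}=1$ and $Q^{(n)}[Z_n]<\frac1n$.
They are bounded in $H^1$, so a subsequence converges weakly, and locally
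uniformly, to some $Z$ orthogonal to the $e_i$. For large $n$, the potential
matrices are at least $cI$, with $c>0$, outside a fixed compact interval.
This forces $Z\ne0$, and Fatou's lemma gives $Q_m[Z]\le0$.
This contradicts the choice of the $e_i$. We fix $n$ satisfying \eqref{trunc}.

\emph{Step 2: Pointwise bounds.}
Let $S=\sum_{j\ne0}w_j^2$. On $t\ge-n$, both $f$ and $W$ are bounded below, so
\[
 S(t)\le\sum_{j\ne0}\int_t^\infty(\dot w_j^2+w_j^2)\le C\cG,\qquad
 \int_{-n}^\infty S\,dt\le C\cG.
\]
The angular mean of $|w|^2$ is $w_0^2+S$. For $\cG\le1$, Jensen's inequality gives
$\int_{-n}^\infty(\dot w_0^2+(1-w_0^2)^2)\,dt\le C\cG$. Hence
$|1-w_0^2|\le C\sqrt{\cG}$ on $t\ge-n$.

\emph{Step 3: The potential term.}
The coefficient of $\cos m\theta$ in $|w|^2$ differs from $2w_0(w_{-1}+w_1)$ by at
most $2S$. We use Bessel's inequality and the bound
$(a-S)_+^2\ge(1-\frac1{2n})a^2-2nS^2$ for $a\ge0$. If $\varrho$ is small and $t\ge-n$, we obtain
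\[
 \frac1{4\pi}\int_0^{2\pi}(1-|w|^2)^2d\theta
 \ge\big(|w_0||w_{-1}+w_1|-S\big)_+^2
 \ge\Big(1-\frac1n\Big)(w_{-1}+w_1)^2-2nS^2.
\]
Insert this in \eqref{LM}, after replacing $W$ by the smaller weight
$\min(W,n)\mathbf 1_{\{t\ge-n\}}$. Since $jm(jm+2q)\ge1$ for $|j|\ge2$,
\[
 \frac{\cE(u)}\pi\ge Q^{(n)}[fw_{-1},fw_1]+\sum_{|j|\ge2}\int f^2w_j^2
 -2n^2\int_{-n}^\infty f^2S^2
 \ge\Big(\frac1n-C\varrho\Big)\int_\R f^2S\,dt.
\]
For small $\varrho$ this gives $\int f^2w_{-1}^2\le C\cE(u)$.
The second inequality in \eqref{crude} completes the proof.
\end{proof}

The last lemma of this section says that one Taylor coefficient detects the
standard vortex. Its proof is Mironescu's Pohozaev argument \cite{Mironescu},
which we include for the reader's convenience.

\begin{lemma}\label{origin}
Let $u\in\cS$ be a solution of \eqref{equation} of degree $q$ with $\cP(u)<\infty$.
Then $u=\alpha(u)\bar z^\nu+O(r^{\nu+1})$ at the origin, with $\alpha(u)\in\R$.
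If $\alpha(u)=0$, then $u=\pm V_q$.
\end{lemma}
\begin{proof}
By \eqref{symmetry}, the Taylor series of $u$ has real coefficients and contains
only monomials $z^a\bar z^b$ with $a-b\equiv q\pmod m$. This proves the first
assertion. By the equation, the lowest nonzero homogeneous term is harmonic.
The only admissible harmonic monomial of degree less than $q$ is $\bar z^\nu$.
Thus $\alpha(u)=0$ implies $u=O(r^q)$.

The function $v=u/f$ satisfies
$\ddot v+2\fz\dot v+v_{\theta\theta}+q^2v+Wv(1-|v|^2)=0$. Therefore
\[
 H(t)=\int_0^{2\pi}\Big(|\dot v|^2-|v_\theta|^2+q^2|v|^2-\frac W2(1-|v|^2)^2\Big)d\theta
\]
has derivative $\dot H=-\int_0^{2\pi}\big(4\fz|\dot v|^2+\frac12\dot W(1-|v|^2)^2\big)d\theta\le0$.
As $t\to-\infty$, we have $\dot v\to0$, and $v$ tends in $C^1(S^1)$ to a linear
combination of $e^{\pm iq\theta}$. Hence $H(-\infty)=0$.
By Lemma~\ref{quant}, $H\to0$ along a sequence $t\to\infty$.
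It follows that $\dot v=0$, $|v|=1$ and $v_{\theta\theta}+q^2v=0$.
The degree and the reflection symmetry give $v=\pm e^{iq\theta}$.
\end{proof}

\section{Potential energy and vortex escape}\label{escape}

We now consider solutions on expanding disks. A small forcing term is
allowed, since it will be needed to separate the minimax levels.
Suppose that $u\in X_R$ solves
\begin{equation}\label{forced}
 -\Delta u=u(1-|u|^2)+g\quad\text{in }B_R,\qquad g\in\cS\cap C_c^\infty(B_1).
\end{equation}
Multiplying by $x\cdot\nabla u$, we obtain the Pohozaev identity
\begin{equation}\label{poho}
 \frac12\cP(u)-\pi q^2+\operatorname{Re}\int\bar g\,(x\cdot\nabla u)\,dx
 =-\frac R2\int_{\partial B_R}|\partial_ru|^2\,ds,
\end{equation}
where $\partial_ru$ is taken from inside. The next proposition shows that no
vortex escapes when the right side tends to zero. The comparison of phases in its proof follows
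\cite[\S2]{BMR} and \cite[Proposition~2.8]{CLWY}.

\begin{proposition}\label{compact}
Let $R_n\to\infty$, and let $u_n\in X_{R_n}$ solve \eqref{forced} with
$g_n\to0$ in $C^\infty$. Assume that
$R_n\int_{\partial B_{R_n}}|\partial_ru_n|^2\,ds\to0$.
Then a subsequence converges in $C^\infty_{\rm loc}(\R^2)$ to a solution
$u\in\cS$ of \eqref{equation} with
\[
 \deg(u,\infty)=q,\qquad \cP(u)=2\pi q^2,\qquad \cE(u)=\lim_{n\to\infty}\cE(u_n).
\]
\end{proposition}
\begin{proof}
\emph{Step 1: Translated limits.}
For large $n$, the maximum principle gives $|u_n|\le2$, and elliptic estimates
bound $u_n$ in $C^2(\overline{B_{R_n}})$. By \eqref{poho}, $\cP(u_n)\to2\pi q^2$.

The maps $u_n$ are uniformly Lipschitz on $\R^2$. They satisfy the
Ginzburg--Landau equation on the whole plane up to three errors: $g_n$, the measure
$\partial_ru_n\,ds$ on $\partial B_{R_n}$, and a term $O(R_n^{-2})$ outside
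$B_{R_n}$. All three tend to zero locally, uniformly under translations.
So for any points $x_n$, a subsequence of $u_n(x_n+\cdot)$ converges locally
uniformly to an entire solution, to which Lemma~\ref{quant} applies.
If $R_n-|x_n|$ is bounded above, this limit is constant on a half plane, and
hence everywhere by analyticity.

We select centers, passing to subsequences as needed. The first center is the
origin. Let $u$ be the limit there and $c$ its degree. Suppose that
$x_n\in\overline{B_{R_n}}$ moves infinitely far from all centers chosen so far, and
that $|1-|u_n||+|\nabla u_n|$ stays bounded below at $x_n$. The corresponding limit is then
nonconstant and has degree $d_j\ne0$. We add the $m$ points $e^{2\pi il/m}x_n$ to
the centers. Their mutual distances diverge, and their limits have the same
degree. They account for potential energy $2\pi md_j^2$, so the process stops
after $J\ge0$ orbits. Let $\delta_n$ be the distance to the set of centers. Then
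\[
 \omega(L):=\limsup_n\sup_{B_{R_n}\cap\{\delta_n\ge L\}}
 \big(|1-|u_n||+|\nabla u_n|\big)\to0\qquad\text{as }L\to\infty.
\]
Fix $L_0\ge1$ with $\omega(L_0)<\frac12$, and put
$\Omega_L=B_{R_n}\cap\{\delta_n>L\}$. Additivity of the degree gives
\begin{equation}\label{degsum}
 q=c+m\sum_{j=1}^Jd_j.
\end{equation}

\emph{Step 2: The phase.}
On $\Omega_{L_0}$, set $\rho=|u_n|$ and $\bP=\nabla\arg u_n$. Writing $d_a$ for
the degree of the limit at the center $a$, define
\[
 \bP_0=\nabla\sum_ad_a\big(\arg(z-a)+\arg(R_n^2-\bar az)\big).
\]
Then $|\bP_0|\le C/\delta_n$ in $B_{R_n}$. The fields $\bP$ and $\bP_0$ have the same
periods, and the same tangential component on $\partial B_{R_n}$. Thus
$\bP-\bP_0=\nabla\psi_n$, where $\psi_n$ is single valued and vanishes on
$\partial B_{R_n}$. The field
\[ \mathbf Z=\rho^2\bP-\bP_0=\rho^2\nabla\psi_n-(1-\rho^2)\bP_0
\]
has zero divergence and zero flux through each circle $\partial B_L(a)$.
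At the origin, where $g_n$ is supported, the flux vanishes by reflection symmetry.
Testing with $\psi_n$, we obtain for fixed $L\ge L_0$ and large $n$
\begin{equation}\label{phase}
 \int_{\Omega_L}\rho^2|\nabla\psi_n|^2
 =\int_{\Omega_L}(1-\rho^2)\bP_0\cdot\nabla\psi_n
 -\sum_a\int_{\partial B_L(a)}(\psi_n-\langle\psi_n\rangle_a)\,\mathbf Z\cdot\mathbf n.
\end{equation}
Here $\langle\cdot\rangle_a$ is the mean on the circle and $\mathbf n$ points out of
the disk. The first term on the right is at most
$CL^{-1}\|\nabla\psi_n\|_{L^2(\Omega_L)}$. For $L=L_0$ the boundary terms are bounded.
Hence $\nabla\psi_n$ is bounded in $L^2(\Omega_{L_0})$. It is also bounded pointwise, so
\begin{equation}\label{L3}
 \|\bP\|_{L^3(\Omega_{L_0})}\le C.
\end{equation}

\emph{Step 3: The modulus.}
The function $h=1-\rho$ vanishes on $\partial B_{R_n}$ and solves
$-\Delta h+\rho(1+\rho)h=\rho|\bP|^2$ in $\Omega_{L_0}$. We test with $\zeta^2h$, where
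$\zeta=0$ for $\delta_n\le L$, $\zeta=1$ for $\delta_n\ge2L$, and
$|\nabla\zeta|\le1/L$. By \eqref{L3},
\begin{equation}\label{modulus}
 \limsup_n\int_{\Omega_{2L}}(|\nabla h|^2+h^2)
 \le C\limsup_n\int_{\Omega_L}|\bP|^4+\frac C{L^2}
 \le C\omega(L)+\frac C{L^2}.
\end{equation}
Thus no potential energy is lost away from the centers. Lemma~\ref{quant} yields
\begin{equation}\label{potsum}
 q^2=c^2+m\sum_{j=1}^Jd_j^2.
\end{equation}

\emph{Step 4: Parity.}
Let $d=\sum_jd_j$. From \eqref{degsum} and \eqref{potsum},
\[
 d(2q-md)=\sum_{j=1}^Jd_j^2.
\]
If $J\ge1$, then $0<d<2q/m<2$, so $d=1$. The left side is then even, since $m$ is
even. The right side is congruent to $d=1$ modulo $2$. This contradiction shows that
$J=0$ and $c=q$. The smooth convergence follows from elliptic regularity.

\emph{Step 5: The energy.}
Now $\bP_0=q\nabla\theta$ is tangent to the circles about the origin. By Poincar\'e's
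inequality, the boundary term in \eqref{phase} is at most
$CL\int_{\partial B_L}|\nabla\psi_n|^2$. For fixed $L$, this converges to the same
expression for the phase $\psi$ of $u$. Since $\nabla\psi\in L^2$, the latter tends to
zero along a sequence $L\to\infty$. Hence
$\lim_{L\to\infty}\limsup_n\int_{\Omega_L}|\nabla\psi_n|^2=0$.
Together with \eqref{modulus}, \eqref{tail} and the local convergence, this gives
$\cE(u_n)\to\cE(u)$.
\end{proof}

\section{The minimax construction}\label{minimax}

This section proves Theorem~\ref{criterion}. We construct the sphere of low
energy, define the minimax levels on disks, and then select critical points to
which Proposition~\ref{compact} applies. Let
$\B=\{y\in\R^k:|y_1|+\dots+|y_k|\le1\}$.

\subsection{A sphere of vortex configurations}
A point of $\partial\B$ encodes a partition of an interval with signs, as in the
theorem of Hobby--Rice \cite{HR}. We place rings of vortices at the changes of sign.

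\begin{lemma}\label{sphere}
For all large $L$, there is a continuous map $\gamma_0:\partial\B\to X_{3L}$ with
$\gamma_0(-y)=\sT\gamma_0(y)$ and
\[
 \cE(\gamma_0(y))\le-\pi m\log L+C,
\]
where $C$ is independent of $L$ and $y$.
\end{lemma}
\begin{proof}
\emph{Step 1: Singular maps.}
For $y\in\partial\B$, put $L_i=L(|y_1|+\dots+|y_i|)$ and $L_0=0$.
For real $\xi$, define
\[
 \varepsilon_y(\xi)=\sgn y_i\ \text{ if }L_{i-1}^m<|\xi|<L_i^m,\qquad
 \varepsilon_y(\xi)=\sgn\xi\ \text{ if }|\xi|>L^m.
\]
Let $\Psi_y$ be the Poisson extension of $\frac\pi2(1-\varepsilon_y)$ to the upper
half plane, continued by $\Psi_y(\bar\xi)=-\Psi_y(\xi)$. Set
\[
 v_y(z)=e^{-i\nu\theta}e^{i\Psi_y(z^m)}.
\]
Then $v_y\in\cS$, and $y\mapsto v_y$ is continuous into $L^1_{\rm loc}$.
Since $\varepsilon_{-y}(\xi)=-\varepsilon_y(-\xi)$, we have $v_{-y}=\sT v_y$.

The function $\varepsilon_y$ has exactly one jump in $\{\pm L^m\}$. Its other jumps form at
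most $k-1$ pairs $\pm\xi_i$, with opposite directions in each pair.
Moreover, $\Psi_y$ is the sum of the functions $\pm\arg(\xi-\xi_*)$ over the jumps
$\xi_*$, with alternating signs. Therefore
\[
 v_y=\prod_{a\in\Sigma}\Big(\frac{z-a}{|z-a|}\Big)^{d_a},
\]
where the finite set $\Sigma\subset\overline{B_L}$ has the following properties.
It contains the origin, with $d_0=-\nu$. It has at most $m(2k-1)$ other points,
which lie on the $2m$ rays $\theta\in\frac\pi m\mathbb Z$ and have $d_a=\pm1$.
The signs alternate along each ray. Finally, for $s<L$ the degrees of the points with
$0<|a|\le s$ add up to zero.

\emph{Step 2: The Dirichlet integral.}
Let $\mathfrak d=\dist(\cdot,\Sigma)$ and $G(s)=\log_+\frac L{1+s}$. We claim that
\begin{equation}\label{dirichlet}
 \frac12\int_{B_{3L}\cap\{\mathfrak d\ge1\}}|\nabla v_y|^2
 \le\pi\sum_{a,b\in\Sigma}d_ad_bG(|a-b|)+C.
\end{equation}
Indeed, let $\mathbf F_a=(z-a)/(1+|z-a|^2)$. On $\{\mathfrak d\ge1\}$ we have
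$|\nabla v_y|=|\sum_ad_a\mathbf F_a|+O(\mathfrak d^{-3})$. The integral of
$\mathbf F_a\cdot\mathbf F_b$ over $|z-a|\le2(1+|a-b|)$ is bounded. Outside that disk,
$\mathbf F_a\cdot\mathbf F_b=|z-a|^{-2}+O((1+|a-b|)|z-a|^{-3})$. Hence
$\int_{B_{3L}}\mathbf F_a\cdot\mathbf F_b=2\pi G(|a-b|)+O(1)$, and the claim follows.

Consider first the pairs on a common open ray. For fixed $a$, the terms with
$|b|>|a|$ form an alternating sum with decreasing absolute values and a nonpositive
first term. Their sum is thus nonpositive. So all these pairs together contribute at most
the diagonal terms, that is, at most $m(2k-1)\log L$.
For every other pair, $|a-b|$ is comparable to $\max(|a|,|b|)$.
Let $D_l(s)$ be the total degree on the $l$th open ray in $\overline{B_s}$.
Up to a bounded error, these pairs contribute
\[
 \int_0^{L-1}\Big[\Big(-\nu+\sum_lD_l(s)\Big)^2-\sum_lD_l(s)^2\Big]\frac{ds}{1+s}
 \le\nu^2\log L.
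\]
Since $\nu^2+2km=q^2$, the right side of \eqref{dirichlet} is at most
$\pi(q^2-m)\log L+C$.

\emph{Step 3: Smoothing.}
Let $\eta$ be a radial mollifier supported in $B_1$, and let $\tilde v=\eta*v_y$.
Then $|\tilde v|\le1$ and $|\nabla\tilde v|\le C$. On $\{\mathfrak d\ge2\}$ we have
$|\nabla\tilde v|^2\le\eta*|\nabla v_y|^2$ and $1-|\tilde v|^2\le C\mathfrak d^{-2}$. Hence
\[
 E(\tilde v;B_{2L})\le\pi(q^2-m)\log L+C.
\]
For $2L\le r\le3L$, write $\tilde v=\rho e^{i(q\theta+\psi)}$ with $\psi$ odd in $\theta$.
There $1-\rho\le CL^{-2}$ and $|\nabla\rho|+|\nabla\psi|\le C/L$, so $|\psi|\le C$.
Let $\zeta$ be a radial cutoff, equal to one for $r\le2L$ and to zero for $r\ge3L$,
with $|\nabla\zeta|\le C/L$. Define $\gamma_0(y)=\tilde v$ on $B_{2L}$, and
\[
 \gamma_0(y)=(1-\zeta(1-\rho))e^{i(q\theta+\zeta\psi)}\qquad\text{for }r\ge2L.
\]
The annulus $2L<r<3L$ carries bounded energy. The map $\gamma_0$ is continuous and
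equivariant, and subtracting $\pi q^2\log(3L)$ gives the estimate.
\end{proof}

\subsection{The minimax levels}
Fix $L$ so that $\cE\circ\gamma_0\le-1$, and put $\delta=\kappa\varrho$ with the
constants of Proposition~\ref{barrier}. Let
$u_*=\min\{1,f(r)/f(R_*)\}e^{iq\theta}$. Then $\sT u_*=u_*$ and
$\cE(u_*)=\cG(u_*)\to0$ as $R_*\to\infty$. We fix $R_*\ge3L$ so that this value is less
than $\min\{\varrho,\delta/4\}$.

For $R\ge R_*$, let $\Gamma_R$ be the set of continuous maps $\gamma:\B\to X_R$ such that
\[
 \gamma(-y)=\sT\gamma(y),\qquad \gamma(0)=u_*,\qquad \gamma=\gamma_0\text{ on }\partial\B.
\]
Linear interpolation along rays shows that $\Gamma_R$ is nonempty. For $K<j\le k$, define
\[
 \mathcal A_j(R)=\{\gamma(F^{-1}(0)):\ \gamma\in\Gamma_R,\
 F:\B\to\R^{k-j}\text{ odd and continuous}\}.
\]
Let $\beta(u)=\operatorname{Re}\int u\bar\varphi\,dx$, where
$\varphi\in\cS\cap C_c^\infty(B_1)$ satisfies $\sT\varphi=-\varphi$. The function $\varphi$
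will be chosen later. We put
\[
 Y=\frac1{1+\beta^2},\qquad \cE_h=\cE+hY,\qquad
 c_j(R,h)=\inf_{\mathsf A\in\mathcal A_j(R)}\max_{\mathsf A}\cE_h\qquad(h\ge0).
\]
The level $c_j(R,h)$ is nonincreasing in $R$. It is nondecreasing and $1$-Lipschitz in $h$.
The value $c_j(R,0)$ does not depend on $\varphi$.

\begin{lemma}\label{levels}
We have $c_j(R,h)\ge\delta$ for $K<j\le k$, and
$c_{j+1}(R,h)\ge c_j(R,0)+h$ for $K<j<k$.
\end{lemma}
\begin{proof}
Let $\gamma$ and $F$ define a member of $\mathcal A_j(R)$. By \eqref{crude},
$\cG\circ\gamma\ge1$ on $\partial\B$. So $O=\{\cG\circ\gamma<\varrho\}$ is a symmetric open
neighborhood of zero, and $\cG\circ\gamma=\varrho$ on $\partial O$.
The map $(F,\boldsymbol\ell\circ\gamma):\partial O\to\R^{k-j+K}$ is odd, and $k-j+K<k$.
By the Borsuk--Ulam theorem it has a zero. At this point $\cE\circ\gamma\ge\delta$,
by Proposition~\ref{barrier}.

If $\mathsf A\in\mathcal A_{j+1}(R)$ is defined by $\gamma$ and $F$, then
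$\mathsf A\cap\{\beta=0\}\in\mathcal A_j(R)$, since it is defined by $\gamma$ and
$(F,\beta\circ\gamma)$. On this set $Y=1$, which proves the second inequality.
\end{proof}

The next lemma turns the variation of the levels into information about a
critical point.

\begin{lemma}\label{select}
Let $K<j\le k$, $R\ge R_*$, $0\le\vartheta\le\delta/4$ and $b\in\R$. Suppose that
$c_j(eR,\vartheta)-c_j(R,0)>b$. Then there are $R'\in[R,eR]$, $h\in[0,\vartheta]$, and a
critical point $u$ of $\cE_h$ on $X_{R'}$ at the level $c_j(R',h)$, such that
\begin{equation}\label{selected}
 \vartheta Y(u)-\frac{R'}2\int_{\partial B_{R'}}|\partial_ru|^2\,ds\ge b.
\end{equation}
\end{lemma}
\begin{proof}
Let $\phi(s)=c_j(e^sR,\vartheta s)$. Since $\phi(s)-\vartheta s$ is nonincreasing, there is
a largest $s\in[0,1]$ with $\phi(s)\le\phi(0)+bs$. By assumption $s<1$.
Put $R'=e^sR$, $h=\vartheta s$ and $c=\phi(s)$. Suppose that no critical point at the level $c$
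satisfies \eqref{selected}. We show that $\phi(s+\epsilon)\le c+b\epsilon$ for small
$\epsilon>0$, which contradicts the choice of $s$.

The functional $\cE_h$ is $C^1$ on $X_{R'}$, has bounded sublevel sets, and satisfies the
Palais--Smale condition. By symmetry, its critical points solve \eqref{forced} with
$g=2h\beta(u)Y(u)^2\varphi$. Let $D_\epsilon u=u(e^{-\epsilon}\,\cdot)\in X_{e^\epsilon R'}$. Then
\[
 \cE(D_\epsilon u)=\cE(u)-\pi q^2\epsilon+\tfrac14(e^{2\epsilon}-1)\cP(u),
\]
and $\beta(D_\epsilon u)$ is smooth in $(\epsilon,u)$. So
$\partial_\epsilon[\cE_{h+\vartheta\epsilon}(D_\epsilon u)]$ is continuous in $(\epsilon,u)$ and
bounded on bounded sets. At $\epsilon=0$ and at a critical point, \eqref{poho} shows that
it equals the left side of \eqref{selected}. The critical set at the level $c$ is compact.
It therefore has an invariant neighborhood $\mathcal N$ such that, for some $b'<b$
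and all small $\epsilon>0$,
\[
 \cE_{h+\vartheta\epsilon}(D_\epsilon u)\le\cE_h(u)+b'\epsilon\qquad\text{on }\mathcal N.
\]
The equivariant deformation lemma \cite[Chapter~II, \S3]{Struwe} provides
$\epsilon_0\in(0,\delta/4)$ and a continuous equivariant map $\Phi:X_{R'}\to X_{R'}$ with three
properties. It does not increase $\cE_h$, it is the identity on $\{\cE_h\le\delta/2\}$, and
\[
 \Phi(\{\cE_h\le c+\epsilon_0\})\subset\{\cE_h\le c-\epsilon_0\}\cup\mathcal N.
\]
Let $\chi:\R\to[0,1]$ be continuous, equal to zero below $\delta/2$ and to one above
$3\delta/4$. Define $\Phi_\epsilon(u)=D_{\epsilon\chi(\cE_h(u))}u$.
The map $\Phi_\epsilon\circ\Phi$ is continuous and equivariant. It fixes $u_*$ and the image of
$\gamma_0$, so it sends $\mathcal A_j(R')$ into $\mathcal A_j(e^\epsilon R')$.

Choose $\mathsf A\in\mathcal A_j(R')$ with $\max_{\mathsf A}\cE_h\le c+(b-b')\epsilon$, and let
$u\in\Phi(\mathsf A)$. If $\cE_h(u)\le c-\epsilon_0$, then
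$\cE_{h+\vartheta\epsilon}(\Phi_\epsilon u)\le c-\epsilon_0+C\epsilon\le c+b\epsilon$ for small
$\epsilon$. Otherwise $u\in\mathcal N$ and $\Phi_\epsilon u=D_\epsilon u$, and the same bound
$c+b\epsilon$ holds. This proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{criterion}]
By Lemma~\ref{levels}, the limits $\bar c_j=\lim_{R\to\infty}c_j(R,0)$ exist and
$\delta\le\bar c_{K+1}\le\dots\le\bar c_k<\infty$.

\emph{Existence.}
Choose $R_n\to\infty$ with $c_j(eR_n,0)-c_j(R_n,0)>-1/n$. Lemma~\ref{select}, with
$\vartheta=0$ and $b=-1/n$, gives critical points which satisfy the hypotheses of
Proposition~\ref{compact}. We obtain a solution $u\in\cS$ of degree $q$ with
$\cP(u)=2\pi q^2$ and $\cE(u)=\bar c_j>0$. Since $\cE(\pm V_q)=0$, Lemma~\ref{origin}
shows that $\alpha(u)\ne0$.

\emph{The levels are distinct.}
Suppose that $\bar c_j=\bar c_{j+1}$. Let $\eta_n(r)$ be a smooth probability density
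supported in $(\frac1{2n},\frac1n)$, and take
\[
 \varphi_n=\frac n{2\pi}\,r^{-\nu-1}\eta_n(r)e^{-i\nu\theta}.
\]
Denote the associated functionals by $\beta_n$ and $Y_n$. By Taylor's formula,
$\beta_n(u_n)/n\to\alpha(u)$ whenever $u_n\to u$ in $\cS\cap C^\infty(B_1)$.
Choose $\vartheta_n\in(0,\delta/4)$ so small that $\vartheta_n\to0$ and
$\vartheta_n\varphi_n\to0$ in $C^\infty$. By Lemma~\ref{levels}, with $\varphi=\varphi_n$,
\[
 c_{j+1}(eR,\vartheta_n)-c_{j+1}(R,0)\ge\vartheta_n+c_j(eR,0)-c_{j+1}(R,0)>\vartheta_n/2
\]
for all large $R$. Apply Lemma~\ref{select} with $b=\vartheta_n/2$ and such an $R\ge n$.
It gives critical points $u_n\in X_{R_n'}$ with $\cE(u_n)\to\bar c_{j+1}$,
\[
 Y_n(u_n)\ge\frac12,\qquad R_n'\int_{\partial B_{R_n'}}|\partial_ru_n|^2\,ds\le\vartheta_n.
\]
Their forcing terms tend to zero in $C^\infty$. Proposition~\ref{compact} yields a limit
$u$ with $\cE(u)=\bar c_{j+1}>0$. Since $|\beta_n(u_n)|\le1$, we have $\alpha(u)=0$.
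This contradicts Lemma~\ref{origin}.
\end{proof}

\section{Morse indices and the proof of the main theorem}\label{indices}

It remains to bound $K(q,m)$. We first reduce $Q_m$ to a scalar form and compare it with
the equations of Bessel and Airy. This gives $K(q,2q-6)\le2$ for all $q\ge7$.
We then estimate $K(q,m)$ for large $q$ and sum over $m$.

Assume $q\ge7$. Lemma~\ref{Pbound} shows that
\begin{equation}\label{P}
 \fp\le P_q:=q^2+\frac{\lambda^2}9+\frac{3\lambda}5,\qquad \lambda=(2q^2)^{1/3}.
\end{equation}
In particular $\fp<\mu^2$. For $\Pi<(\mu^2+r^2)/2$, define
\[
 \mathcal V(\Pi)=\nu^2+r^2-2\Pi-\frac{(r^2-\Pi)^2}{\mu^2+r^2-2\Pi}
 =\min_{c\in\R}\big[\nu^2-\Pi+(\mu^2-\Pi)c^2+(r^2-\Pi)(1+c)^2\big].
\]
The second expression shows that $\mathcal V$ decreases in $\Pi$.
Let $V=\mathcal V(\fp)$, which is a bounded function of $t$. The following reduction is
that of \cite[Lemma~3.1 and Proposition~3.2]{DPLMWY}.

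\begin{lemma}\label{nodes}
Suppose that $\int_\R(\dot A^2+VA^2)\,dt\ge0$ for every $A\in H^1(\R)$ which vanishes at $n$
given points. Then $K(q,m)\le n$.
\end{lemma}
\begin{proof}
With $\Xi=\mu^2-\fp+W>0$, completing the square gives
\[
 Q_m[A,B]=\int_\R(\dot A^2+VA^2)\,dt+\int_\R\big(\dot B^2+\Xi\,(B+WA/\Xi)^2\big)dt.
\]
If $K(q,m)>n$, some nonzero combination $(A,B)$ of the $e_i$ has $A=0$ at the given points.
Since $Q_m[A,B]\le0$, the second integral vanishes. Thus $B=0$, and then $A=0$,
a contradiction.
\end{proof}

We shall check the hypothesis on each interval between consecutive points.
If $\psi>0$ and $\ddot\psi\le V\psi$ on an open interval, Jacobi's identity and density give
$\int(\dot A^2+VA^2)\ge0$ for all $A$ in $H_0^1$ of that interval.

Let $P_q\le P<\mu^2$ and $\tau=\log(r/\sqrt P)$. From $\fp\le\min(r^2,P)$ we obtain
\begin{equation}\label{Vlower}
 V\ge\begin{cases}\nu^2-r^2,&\tau\le0,\\ \nu^2-P+Ph_\varkappa(\tau),&\tau\ge0,\end{cases}
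 \qquad h_\varkappa(\tau)=\frac{\varkappa(e^{2\tau}-1)}{e^{2\tau}-1+\varkappa},\quad
 \varkappa=\frac{\mu^2}P-1.
\end{equation}
In particular $V\ge\nu^2-r^2$ everywhere. The function $h_\varkappa$ increases with $\tau$
and with $\varkappa$. It is convex for $e^{2\tau}<\varkappa-1$ and concave afterwards.
For $0\le\tau\le1$,
\begin{equation}\label{lines}
 h_3(\tau)\ge2\tau,\qquad h_{3.6}(\tau)\ge2.3\tau-0.03.
\end{equation}
On the convex parts, use the tangents at $e^{2\tau}=1$ and at $e^{2\tau}=1.5$, respectively.
The second tangent has slope greater than $2.31$ and intercept greater than $-0.0299$.
On the concave parts, it is then enough to note that $h_3(1)>2.04$ and $h_{3.6}(1)>2.3$.

\begin{proposition}\label{indexbound}
For every integer $q\ge7$, we have $K(q,2q-6)\le2$.
\end{proposition}
\begin{proof}
Here $\nu=q-6$ and $\mu=3q-6$. Let $j_{\nu,l}$ be the $l$th positive zero of $J_\nu$.
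We apply Lemma~\ref{nodes} with the two points $r=j_{\nu,1}$ and $r=r_*$, where
$r_*\le j_{\nu,2}$ is chosen below. The function $|J_\nu(r)|$ satisfies
$\ddot\psi=(\nu^2-r^2)\psi\le V\psi$ away from its zeros. So the form is nonnegative on
$r<r_*$, and it remains to prove
\begin{equation}\label{last}
 \int_{r>r_*}(\dot A^2+VA^2)\,dt\ge0\qquad\text{if }A=0\text{ at }r=r_*.
\end{equation}
We use the standard values
\[
 j_{1,2}>7.0155,\quad j_{2,2}>8.41,\quad j_{3,2}>9.76,\quad j_{4,2}>11.06,\quad j_{5,2}>12.338.
\]

\emph{The case $q=7$.}
Take $r_*=\sqrt{50/1.016}<7.0152$. Then \eqref{last} follows from Lemma~\ref{seven}.

\emph{A sufficient condition for $q\ge8$.}
Let $(a,b)=(2,0)$ with $\varkappa\ge3$, or $(a,b)=(2.3,0.03)$ with $\varkappa\ge3.6$.
Put $\Lambda=aP$ and $\tau_*=\log(r_*/\sqrt P)$. We claim that \eqref{last} holds if
\begin{equation}\label{airy}
 (1+b)P-\nu^2-\Lambda\tau_*\le2.3\,\Lambda^{2/3},\qquad \Lambda^{1/3}(1-\tau_*)\ge4.3.
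\end{equation}
By \eqref{Vlower} and \eqref{lines}, $V\ge0$ for $\tau\ge1$ and
$V\ge\nu^2-(1+b)P+\Lambda\tau$ for all $\tau\le1$. Thus $V\ge\Lambda^{2/3}\xi$ on $[\tau_*,1]$,
where $\xi=\Lambda^{1/3}(\tau-\tau_*)-2.3$. Let $\psi=\Ai(\xi)+\frac1{50}\Bi(\xi)$. We have
\[
 \Ai(-2.3)>0.026,\quad \Bi(-2.3)>-0.46,\quad \Ai'(2)>-0.054,\quad \Bi'(2)>4.
\]
On $[-2.3,\infty)$, the function $\Ai$ is positive and $\Bi/\Ai$ increases. So $\psi>0$ there,
and $\dot\psi>0$ for $\xi\ge2$. In particular $\dot\psi>0$ at $\tau=1$. Jacobi's identity gives
$\int_{\tau_*}^1(\dot A^2+VA^2)\ge(\dot\psi/\psi)A^2|_{\tau=1}\ge0$, and the claim follows.

\emph{The cases $q=8,9,10$.}
We take $(a,b)=(2.3,0.03)$ and the following values, for which $P\ge P_q$.
\[
\begin{array}{cccccc}
 \toprule
 q&P&r_*&\varkappa&1.03P-\nu^2-\Lambda\tau_*&2.3\,\Lambda^{2/3}\\
 \midrule
 8&69.9&8.4&>3.6&<67.3&>67.9\\
 9&87.6&9.7&>4&<74.1&>79\\
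 10&107.4&11&>4&<80&>90\\
 \bottomrule
\end{array}
\]
In all three cases $\Lambda^{1/3}>5.4$ and $\tau_*<0.06$. Hence \eqref{airy} holds.

\emph{The case $q\ge11$.}
We take $(a,b)=(2,0)$, $P=P_q$ and $r_*=q+\frac43$. For $j=j_{\nu,2}$, Watson's formula
\cite[(10.21.17)]{DLMF} shows that, as long as $j\ge\nu+\frac12$,
\[
 \frac{dj}{d\nu}=2j\int_0^\infty K_0(2j\sinh s)e^{-2\nu s}ds
 \ge\int_0^\infty K_0(y)e^{-y}dy=1.
\]
Here $K_0$ is the modified Bessel function, and we substituted $y=2j\sinh s$ and used
$e^{-2\nu s}/\cosh s\ge e^{-y}$.
Thus $j_{\nu,2}\ge\nu+7.338>r_*$ for $\nu\ge5$. We also have $P\le1.07q^2$, so $\varkappa\ge3$.
Since $\Lambda\ge\lambda^3$, $\lambda>6$ and $\tau_*<0.12$, the second condition in \eqref{airy}
holds. For the first, note that
\[
 -\Lambda\tau_*=P\log\frac P{q^2}-2P\log\frac{r_*}q\le1.07(P-q^2)-\frac83q+\frac{16}9.
\]
Moreover $\frac{28}3q\le6.6\lambda^{3/2}\le1.32\lambda^2+8.25\lambda$. Therefore
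\[
 P-\nu^2-\Lambda\tau_*\le\frac{28}3q-34+2.07\Big(\frac{\lambda^2}9+\frac{3\lambda}5\Big)
 \le1.55\lambda^2+9.5\lambda-34<2.3\lambda^2,
\]
because $9.5^2<4\cdot0.75\cdot34$. This proves \eqref{airy}.
\end{proof}

For the multiplicity statement, a bound of Weyl type is enough.

\begin{proposition}\label{weyl}
Fix $0<s_0<1$. As $q\to\infty$, uniformly for $s_0q\le\nu<q$,
\[
 K(q,m)\le\frac q\pi I\Big(\frac\nu q\Big)+o(q),\qquad
 I(s)=\sqrt{1-s^2}-s\arccos s+\frac13(1-s^2)^{3/2}.
\]
\end{proposition}
\begin{proof}
Take $P=P_q=q^2(1+o(1))$ and $s=\nu/\sqrt P$. For large $q$ we have $\varkappa\ge3$.
By \eqref{Vlower} and \eqref{lines}, $V\ge PU_s(\tau)$, where
\[
 U_s=s^2-e^{2\tau}\ \ (\tau\le0),\qquad U_s=s^2-1+2\min(\tau,1)\ \ (\tau\ge0).
\]
This function is nonnegative outside $[\log(s_0/2),\frac12]$, and
$\int\sqrt{(U_s)_-}\,d\tau=I(s)$. Divide that interval into $n$ equal parts $I_i$, and let
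$\omega_i$ be the maximum of $\sqrt{(U_s)_-}$ on $I_i$. Cut each $I_i$ into at most
$1+\sqrt P\omega_i|I_i|/\pi$ pieces of length at most $\pi/(\sqrt P\omega_i)$.
Poincar\'e's inequality on each piece and Lemma~\ref{nodes} give
\[
 K(q,m)\le n+1+\frac{\sqrt P}\pi\sum_i\omega_i|I_i|.
\]
The functions $\sqrt{(U_s)_-}$ are equicontinuous. Let $q\to\infty$ and then $n\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
For $q\ge7$, the even integer $m=2q-6$ satisfies $q<m<2q$ and $q-\frac m2=3$.
By Proposition~\ref{indexbound}, Theorem~\ref{criterion} provides a solution with the stated
properties. It has a zero of order $q-6$, whereas the only zero of $V_q$ has order $q$.
So it is not congruent to $V_q$.

We next show that the solutions of Theorem~\ref{criterion}, for all even $m\in(q,2q)$, are
pairwise noncongruent. The zero set of each is compact, nonempty and invariant under a
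nontrivial rotation about the origin. The smallest closed disk containing it is therefore
centered at the origin, and a congruence between two of these solutions fixes the origin.
It then preserves both $\cE$ and the order of vanishing $m-q$ at the origin.
These two numbers distinguish the solutions. Hence
\[
 N(q)\ge\sum_{\substack{q<m<2q\\ m\text{ even}}}\Big(q-\frac m2-K(q,m)\Big)_+.
\]
The ratios $s=(m-q)/q$ have spacing $2/q$, and $q-\frac m2=q(1-s)/2$.
We apply Proposition~\ref{weyl} and let $s_0\to0$. Since
$\int_0^1I(s)\,ds=\frac\pi4-\frac\pi8+\frac\pi{16}=\frac{3\pi}{16}$, we obtain
\[
 \liminf_{q\to\infty}\frac{N(q)}{q^2}
 \ge\frac12\int_0^1\Big(\frac{1-s}2-\frac{I(s)}\pi\Big)ds
 =\frac12\Big(\frac14-\frac3{16}\Big)=\frac1{32}.\qedhere
\]
\end{proof}

\appendix
\section{Radial inequalities}\label{radial}

This appendix contains the upper bounds for $\fp=r^2(1-f_q^2)$ used in
Section~\ref{indices}. Decimal coefficients of polynomials are exact.
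The first bound comes from the maximum principle for the logarithmic derivative $\fz$.

\begin{lemma}\label{Pbound}
Let $q\ge6$ and $\lambda=(2q^2)^{1/3}$. Then $-\dot\fz\le\frac23\lambda\fz+\frac35\lambda$.
Consequently, $\fp\le q^2+\frac19\lambda^2+\frac35\lambda$.
\end{lemma}
\begin{proof}
Put $v=-\dot\fz$, $b=\frac23\lambda$ and $c=\frac35\lambda$. Since $\fp=q^2+v-\fz^2$ and
$b\fz-\fz^2\le b^2/4$, the second assertion follows from the first.
We have $v\to0$ as $t\to\pm\infty$. So if the first assertion fails, then $v-b\fz$ attains a
maximum greater than $c$. At that point $\dot v=-bv$ and $\ddot v\le b^2v$, which gives
\[
 \dot\fp=(2\fz-b)v,\qquad \ddot\fp\le b^2v-2v^2-2b\fz v.
\]
On the other hand, $\fp=r^2-W$ and $\dot W=2(1+\fz)W$. Hence
\[
 2\fz W=2\fp-\dot\fp,\qquad \fz\ddot\fp=2\fz\dot\fp+(2\fp-\dot\fp)(v-2\fz-2\fz^2).
\]
Combining these relations, we find $F(v)\le0$, where
\[
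 F(v)=(b+2)v^2+\big(2q^2-(b+2)^2\fz+2\fz^2+4\fz^3\big)v-4\fz(1+\fz)(q^2-\fz^2).
\]
This quadratic has a positive leading coefficient and a negative constant term.
As $v>b\fz+c>0$, we reach a contradiction once we show that $F(b\fz+c)>0$.

Set $\fz=\lambda y$ and $\epsilon=1/\lambda\le\frac14$. Then
$\lambda^{-5}F(b\fz+c)=F_0+\epsilon F_1+\epsilon^2F_2$, where
\begin{align*}
 F_0&=\tfrac23y(1+y)(1-2y)^2,\\
 F_1&=\tfrac35-\tfrac{26}{15}y-\tfrac89y^2+\tfrac{56}{15}y^3+4y^4,\\
 F_2&=\tfrac6{25}-\tfrac{22}{15}y^2+4y^3+\epsilon\big(\tfrac{18}{25}-\tfrac{12}5y\big).
\end{align*}
The bounds $4y^4-\frac89y^2\ge-\frac4{81}$ and $y^3\ge\frac{12}{25}y-\frac{16}{125}$ show that
$F_1>0$. The bound $y^3\ge\frac23y^2-\frac19y$ gives
$F_2\ge\frac6{25}-\frac{47}{45}y+\frac65y^2>0$.
\end{proof}

For $q=7$ we need a sharper estimate. We obtain it from an algebraic barrier of the kind
introduced in \cite[\S2]{DPLMWY}. In the remaining two lemmas,
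\[
 q=7,\qquad m=8,\qquad \sigma=50/r^2,\qquad \Theta=\sigma\partial_\sigma=-\tfrac12\partial_t.
\]

\begin{lemma}\label{barrier7}
For $0<\sigma\le1.016$ we have $\fp\le\Pi$, where
\[
 \Pi=\begin{cases}50+12.5\sigma^2,&0<\sigma\le0.4,\\
 41+42.5\sigma-37.5\sigma^2,&0.4\le\sigma\le1.016.\end{cases}
\]
\end{lemma}
\begin{proof}
\emph{Step 1: A subsolution.}
Let $g=D^{-1/2}$, where
\[
 D=1+\sigma+\sigma^2+\sigma^3+2\sigma^4+3\sigma^5+\sigma^6+\sigma^7.
\]
The quantity $\mathcal R=D^2\big(\ddot g/g-49+r^2(1-g^2)\big)$ equals
\begin{align*}
 \mathcal R&=3(\Theta D)^2-2D\,\Theta^2D+D\big(50(D-1)/\sigma-49D\big)\\
 &=(1-4\sigma^2+4\sigma^3)+\sigma^{11}(4-21\sigma+34\sigma^2)+\sigma^5H(\sigma),
\end{align*}
with
\[
 H=34\sigma^{-2}+45\sigma^{-1}-148-100\sigma-72\sigma^2+178\sigma^3+190\sigma^4+80\sigma^5+106\sigma^6.
\]
The first two terms of $\mathcal R$ are positive for $\sigma>0$. Also
$H''\ge204\sigma^{-4}+1068\sigma-144\ge500$, as one sees by distinguishing
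$\sigma\le\frac23$ and $\sigma\ge\frac23$. Since $H(\frac58)>6.8$ and $|H'(\frac58)|<68$,
we get $H\ge6.8-68^2/1000>0$. Thus $\mathcal R>0$.

It follows that $(f\dot g-g\dot f)^{\displaystyle\cdot}>0$ wherever $g>f$. At the left end of a
component of $\{g>f\}$, finite or infinite, $f\dot g-g\dot f\ge0$. So $g/f$ increases on that
component, although it tends to one at the right end. Hence $g\le f$, and
\[
 \fp\le\Pi_D:=r^2(1-g^2)=50+50\sigma^3(1+\sigma-2\sigma^2-\sigma^4)/D.
\]

\emph{Step 2: The range $\sigma\le0.4$.}
Here
\[
 \frac{D(\Pi-\Pi_D)}{12.5\sigma^2}\ge H_1:=(1-3\sigma)(1-3\sigma^2)+2\sigma^4+7\sigma^5.
\]
Clearly $H_1>0$ for $\sigma\le\frac13$. On $[\frac13,0.4]$ the function $H_1$ is convex, with
$H_1(0.38)>0.017$ and $-0.22<H_1'(0.38)<0$. So it is positive there too.

\emph{Step 3: The range $0.4\le\sigma\le1.016$.}
With $y=\sigma-0.6\in[-0.2,0.416]$, the polynomial $M=2D(\Pi-\Pi_D)$ is
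\begin{align*}
 M={}&{-18}+67\sigma-8\sigma^2-108\sigma^3-126\sigma^4+241\sigma^5+87\sigma^6-58\sigma^7+10\sigma^8-75\sigma^9\\
 ={}&0.2501376+0.614464y+57.89728y^2+319.5648y^3-15.792y^4\\
 &-988.04y^5-1416.6y^6-982y^7-395y^8-75y^9.
\end{align*}
For $0\le y\le0.416$, the negative terms add up to at least $-315y^3$, so $M>0$.
For $y=-s$ with $0\le s\le0.2$, the last three terms have a nonnegative sum. Therefore
\[
 M\ge0.25-0.123+s^2\big(57.89-319.57s-15.8s^2+988s^3-1417s^4\big).
\]
The bracket decreases on $[0,0.2]$ and exceeds $-1.1$ at $s=0.2$. Hence $M>0$.
\end{proof}

We conclude with the supersolution used for $q=7$ in Proposition~\ref{indexbound}.

\begin{lemma}\label{seven}
The function $\psi=(1.016-\sigma)\,\sigma^{5.215}e^{\sigma^2-7.657\sigma}$ is positive and satisfies
$\ddot\psi\le V\psi$ for $0<\sigma<1.016$.
\end{lemma}
\begin{proof}
Let $\Gamma=(1.016-\sigma)(11.25-4\sigma)$. Then
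$\Theta\psi/\psi=\frac12(\Gamma-1)-\sigma/(1.016-\sigma)$, and
\begin{align*}
 \ddot\psi/\psi&=(\Gamma-1)^2+2\Theta\Gamma-4\sigma(11.25-4\sigma)\\
 &=108.7849-395.07804\sigma+349.958596\sigma^2-122.512\sigma^3+16\sigma^4\\
 &\le V_0:=108.8-395.1\sigma+350\sigma^2-122.5\sigma^3+16\sigma^4.
\end{align*}
By Lemma~\ref{barrier7}, $V\ge\mathcal V(\Pi)$. Since $\nu^2=1$, $\mu^2=225$ and $\Pi<54$, it
suffices to prove the positivity of
\begin{align*}
 T&=\sigma(225+r^2-2\Pi)(\mathcal V(\Pi)-V_0)\\
 &=50(226-2\Pi-V_0)+\sigma\big[(1-2\Pi-V_0)(225-2\Pi)-\Pi^2\big].
\end{align*}
For $\sigma\le0.4$,
\[
 T=860-8720\sigma+30637.5\sigma^2-36805\sigma^3+4635\sigma^4
 +\sigma^5(7218.75-3062.5\sigma+400\sigma^2).
\]
We drop the last term, which is positive, and put $y=\sigma-0.25\le0.15$. This gives
\[
 T\ge37.8-12.5y+y^2(4771.875-32170y)+4635y^4\ge37.8-1.9-1.3>0.
\]
For $0.4\le\sigma\le1.016$, put $y=\sigma-0.75\in[-0.35,0.266]$. Then
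\begin{align*}
 T={}&1760-13317.4\sigma+43242.3\sigma^2-72524.75\sigma^3+66537.5\sigma^4\\
 &-34731.75\sigma^5+10547.5\sigma^6-1200\sigma^7\\
 ={}&T_0+T_1y+T_2y^2+7427.125y^3+7569.21875y^4-1443y^5+4247.5y^6-1200y^7,
\end{align*}
where $T_0>27$, $0<T_1<19$ and $T_2>2180$. The last two terms have a nonnegative sum, and
$-1443y^5\ge-384y^4$. Thus
\[
 T\ge20+y^2(2180+7427.125y+7185y^2)>0,
\]
because the quadratic in parentheses has negative discriminant.
\end{proof}

\end{document}
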